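\documentclass[11pt]{article}
\usepackage{fullpage}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{algorithm,algorithmic}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Mh}{\widehat{M}}
\newcommand{\St}{\mathcal{S}_{\tau}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\tO}{\widetilde{O}}
\newcommand{\nnz}{\mathrm{nnz}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\tn}[1]{|\!|\!| #1 |\!|\!|}
\renewcommand{\algorithmicrequire}{\textbf{input}}
\renewcommand{\algorithmicensure}{\textbf{output}}

\begin{document}
\title{Low-rank Matrix Completion below Verification Time}
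\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
An incoherent $n\times n$ matrix of rank $r$ is determined by $\tO(nr)$ random entries. Checking a proposed factorization against these entries, one inner product at a time, takes about $nr^2$ operations, and this \emph{verification time} has been regarded as the natural bottleneck for matrix completion. We show that it can be beaten by a polynomial factor at every polynomial rank. For each $\alpha\in(0,1)$ there is $\delta>0$ such that an incoherent matrix of rank $r=n^{\alpha}$ can be recovered to high accuracy from $\tO(nr)$ uniformly sampled entries in $\tO(nr^{2-\delta})$ operations. Under leverage score sampling the same holds for every matrix of this rank. Neither bound depends on the condition number, and the algorithm tolerates deterministic noise.

The main tool is an encoding of the factors of a rank-$r$ matrix, computed in time $O(n^{1+\eta}r)$ for any fixed $\eta>0$, from which each entry is evaluated exactly in polynomially fewer than $r$ operations. The data structure of Alman and Vassilevska Williams for this task needs nearly quadratic preprocessing. As a second application, we compute a relative-error rank-$r$ approximation of a product $AB$ with $r^{1-\delta}$ operations per nonzero of $A$ and $B$, which is below a barrier identified by Musco and Woodruff.
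\end{abstract}
\newpage

\section{Introduction}\label{sec:intro}

Many algorithms for low-rank matrices look at a small set $\Omega$ of entries and fit a factorization $XY^T$ to them. In matrix completion the set is given. In the method of Bhojanapalli, Jain and Sanghavi \cite{BJS} it is drawn on purpose, in order to approximate a matrix or a product of two matrices quickly. In both cases the running time is the number of samples multiplied by the work spent on each sample.

The first of these factors is now well understood: about $nr$ samples are necessary and sufficient. The second was $r^2$ in \cite{BJS}, and later work reduced it to $r$ up to lower order factors \cite{GSYZ,KLLST}. There it seemed to stop, since a single entry of $XY^T$ is a sum of $r$ products. Kelner, Li, Liu, Sidford and Tian \cite{KLLST} call $|\Omega|r\approx nr^2$ the verification time and single it out as the bottleneck to faster completion. Fast matrix multiplication does not apply directly, because a random set of $nr$ positions contains no large dense block.

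We show that the work per sample can be polynomially smaller than the rank. We encode the rows of $X$ and the rows of $Y$ as functions on one common set of size $n^{1+\eta}$. For each pair $(i,j)$ there is a short list of points at which the first encoding displays row $i$ and the second displays row $j$, in both cases up to an error in a known subspace of small relative dimension. The pointwise product of the two encodings is computed once and serves all $n^2$ pairs. Only the low-dimensional errors have to be handled for each pair separately.

\medskip
{\bf Our contributions} are the following three results.
\begin{itemize}
\item {\bf Completion of a low-rank matrix:} Let $M\in\R^{n\times d}$, $n\ge d$, be $\mu$-incoherent of rank $r$, with $d^{\alpha}\le r\le d^{1-\alpha}$. Algorithm~\ref{alg:main} recovers $M$ to relative error $\epsilon$ from $O(\mu nr\log^2 n\log(n/\epsilon))$ uniform samples in $\tO(\mu nr^{2-\delta})$ operations, where $\delta>0$ depends only on $\alpha$. With leverage score sampling, $\mu$ disappears and $M$ may be any matrix of rank $r$. This is our main result (Theorem~\ref{thm:main} and Corollary~\ref{cor:main}). To our knowledge it is the first bound below verification time when $r$ is a small power of the dimension.

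\item {\bf Approximation of a matrix product:} For matrices $A,B$ with $m$ nonzeros in total, dimensions at most $n$, and $r\ge n^{\alpha}$, we find a rank-$r$ approximation of $AB$ within a factor $1+\epsilon$ of optimal, in both the Frobenius and the spectral norm. The cost is $\tO(mr^{1-\delta}/\sqrt{\epsilon})+\tO(n)\cdot\mathrm{poly}(r/\epsilon)$ (Theorem~\ref{thm:product}).

\item {\bf Evaluation of sampled entries:} Both results rest on an exact bilinear algorithm for $XY^T$. After $O(nd^{\eta}r)$ preprocessing it returns any entry in $O(rd^{-\delta_0}+d^{\eta})$ operations, with $\delta_0=\delta_0(\eta)>0$ (Theorem~\ref{thm:entries}). It assumes nothing about the factors or about the entries requested.
\end{itemize}

The saving in the exponent is very small, $\delta=\alpha^{O(1/\alpha)}$ for small $\alpha$, and the hidden constants are very large. The results concern asymptotic complexity, and we report no simulations. They also fall short of time nearly linear in the input: completion in $\tO(nr)$ operations remains open, as does Woodruff's question \cite{Woo} of relative spectral error in input sparsity time.

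\medskip
{\bf Notation}: We write $M^i$ and $M_j$ for row $i$ and column $j$ of $M$, $\sigma_k(M)$ for its singular values, and $M_r$ for a best rank-$r$ approximation. The spectral, Frobenius and nuclear norms are $\|M\|$, $\|M\|_F$ and $\|M\|_*$. The map $\St$ replaces each singular value $\sigma$ by $\max\{\sigma-\tau,0\}$. If $\Omega$ contains $(i,j)$ with probability $p_{ij}$, then $R_\Omega(M)$ equals $M_{ij}/p_{ij}$ on $\Omega$ and zero elsewhere. The letter $C$ stands for a sufficiently large absolute constant, and $\tO$ hides powers of $\log(n/\epsilon)$. Constants in running times may depend on $\alpha$ or $\eta$.

We count arithmetic operations and comparisons on real numbers, and operations on $O(\log n)$-bit indices. A random draw has unit cost, and an eigendecomposition of a symmetric $k\times k$ matrix is charged $O(k^3)$. We never pack several numbers into one real, and we do not analyze finite precision.

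\section{Related results}\label{sec:related}

\begin{table}[t]
\centering
\begin{tabular}{|l|l|l|l|}
\hline
Reference & Assumption & Samples & Computation time\\ \hline
{\bf This paper} & incoherence & $nr$ & $nr^{2-\delta}$\\ \hline
Kelner et al.\ \cite{KLLST} & subspace regularity & $nr^{1+o(1)}$ & $nr^{2+o(1)}$\\ \hline
Kelner et al.\ \cite{KLLST} & incoherence & $nr^{2+o(1)}$ & $nr^{3+o(1)}$\\ \hline
Jain and Netrapalli \cite{JN} & incoherence & $nr^5$ & $nr^7$\\ \hline
Hardt and Wootters \cite{HW} & incoherence & $nr^9$ & $nr^{13}$\\ \hline
\end{tabular}
\caption{Some algorithms for completing an $n\times n$ matrix of rank $r=n^{\alpha}$ from uniform samples. Logarithmic factors and the incoherence parameter are omitted.}
\label{tab:1}
\end{table}

\noindent{\bf Matrix completion:} Order $\mu nr\log n$ uniform samples are necessary \cite{CT}. Nuclear norm minimization needs only logarithmically more \cite{Chen}, and with leverage score sampling it completes any rank-$r$ matrix \cite{CBSW}. Table~\ref{tab:1} lists faster iterative methods. Gu, Song, Yin and Zhang \cite{GSYZ} implement alternating minimization in $\tO(|\Omega|r)$ time. Cai, Lu and You \cite{CLY} recently proved that Riemannian methods succeed with $\tO(\mu nr)$ samples; see also \cite{Opt}. Such methods evaluate a rank-$r$ iterate on the sample, which costs $|\Omega|r$ by the usual procedure. Our sample bound does not improve on these works. Our improvement is in the running time.

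The statistical part of our argument combines known ideas. Repeated soft thresholding with a decreasing threshold is used in \cite{MHT}, and weighted row and entry norms come from \cite{Chen,CBSW}. Expanding singular vectors in powers of the sampling error follows \cite{JN}, and we bound those powers by a leave-one-out argument of the kind used in \cite{DC}. We give a full proof because we need an algorithm in which every step is faster than $nr^2$.

\medskip
\noindent{\bf Low rank approximation of products:} The algorithm of \cite{BJS} approximates $AB$ with an additive spectral error $\epsilon\|AB-(AB)_r\|_F$. Its cost grows with the condition number and with the amount of cancellation in the product. Block Krylov iteration \cite{MM} gives relative error, using $\tO(r/\sqrt\epsilon)$ operations per nonzero. For a single matrix in Frobenius norm the factor $r$ can be removed \cite{CW}. For kernel matrices such as $AA^T$, Musco and Woodruff \cite{MW} showed that relative-error approximation is as hard as multiplying $A$ by an arbitrary matrix with $r$ columns. They concluded that $\Omega(\nnz(A)r)$ time is needed unless that multiplication can be made faster.

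\medskip
\noindent{\bf Selected entries of a product:} The closest earlier work to Section~\ref{sec:entries} is by Alman and Vassilevska Williams \cite{AV}. For $r\le n^{1/18}$ they preprocess two $n\times r$ factors in $O(n^2/r^{0.063})$ time and then return any entry in $O(r^{0.437})$ time. Simplifications and extensions to larger $r$ appear in \cite{KL,Maj,Dual}. These works aim at total time $n^{2-\gamma}$ for some $\gamma>0$. At rank $n^{\alpha}$ we need preprocessing below $n^{1+2\alpha}$, and we accept a much smaller saving per entry to get it.

From \cite{AV} we take the idea of writing each entry as a part shared with many other entries plus a short private part. We realize it differently. We separate messages by the convexity argument of Behrend \cite{Beh} (see also \cite{AMS}), and read them by restricting sums of characters to a subgroup, as in matching vector codes \cite{Efr}. Confining all unwanted messages to one small subspace is the principle of interference alignment \cite{CJ}.

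\section{Low-rank Completion of Matrices}\label{sec:completion}

Let $M\in\R^{n\times d}$, $n\ge d\ge2$, have rank at most $r$ and compact SVD $U\Sigma V^T$. We observe entries of $M+Z$, where $Z$ is a fixed noise matrix. Fix any upper bounds on the leverage scores,
\[
a_i\ge\max\{\|U^i\|^2,1/n\},\qquad b_j\ge\max\{\|V^j\|^2,1/n\},
\]
and measure errors in the norm
\[
\tn{E}=\max\Big\{\|E\|,\ \max_i\frac{\|E^i\|}{\sqrt{a_i}},\ \max_j\frac{\|E_j\|}{\sqrt{b_j}},\ \max_{i,j}\frac{|E_{ij}|}{\sqrt{a_ib_j}}\Big\}.
\]
Then $\|E\|\le\tn{E}\le n\|E\|$ for every $E$, and $\tn{M}=\|M\|$. Algorithm~\ref{alg:main} has two stages.

\medskip
{\em Splitting the sample:} Each position lies in $\Omega$ independently with a known probability $\hat q_{ij}$. We turn $\Omega$ into $T$ independent batches. If $\hat q_{ij}=1$, we put the position into every batch and set $p_{ij}=1$. Otherwise let $p_{ij}=\hat q_{ij}/T$. We keep an observed position with probability $(1-(1-p_{ij})^T)/\hat q_{ij}\le1$, and assign it to batches by $T$ Bernoulli$(p_{ij})$ variables conditioned on not all being zero. Each batch then contains $(i,j)$ with probability $p_{ij}$, independently over batches and positions.

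\medskip
{\em Thresholding:} Each round adds the reweighted residual on one batch to the current estimate and shrinks the singular values of the sum. The threshold is halved from one round to the next. The sum is kept as a rank-$r$ matrix plus a sparse matrix and is never written out.

\begin{algorithm}[t]
\caption{Completion by repeated thresholding}
\label{alg:main}
\begin{algorithmic}[1]
\REQUIRE the values $(M+Z)_{ij}$ and $\hat q_{ij}$ for $(i,j)\in\Omega$; rank $r$; bound $\Delta$; number of rounds $T$
\STATE Split $\Omega$ into batches $\Omega_0,\dots,\Omega_{T-1}$ and set $\Mh^{(0)}=0$
\FOR{$t=0$ to $T-1$}
\STATE $\tau=2^{-t}\Delta/12$
\STATE $S=R_{\Omega_t}(M+Z-\Mh^{(t)})$ and, implicitly, $W=\Mh^{(t)}+S$
\STATE Draw a standard Gaussian $G\in\R^{d\times r}$ and let $k=\lceil C\log n\rceil$
\STATE Let $Q$ be an orthonormal basis of the range of $(WW^T)^kWG$
\STATE $\Mh^{(t+1)}=\St(QQ^TW)$, in factored form
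\ENDFOR
\ENSURE $\Mh=\Mh^{(T)}$
\end{algorithmic}
\end{algorithm}

\begin{theorem}\label{thm:main}
For every $\alpha\in(0,1/2]$ there is $\delta>0$ such that the following holds. Let $d^{\alpha}\le r\le d^{1-\alpha}$, let $\Delta\ge\|M\|$, and let $\zeta>0$ satisfy $200\tn{Z}\le\zeta\le\Delta/2$. Put $T=\lceil\log_2(\Delta/\zeta)\rceil$ and suppose that
\begin{equation}\label{eq:prob}
\hat q_{ij}\ge\min\{1,\ CT(a_i+b_j)\log^2n\}\qquad\text{for all }i,j.
\end{equation}
With probability at least $1-Tn^{-10}$, Algorithm~\ref{alg:main} returns a factored matrix $\Mh$ of rank at most $r$ with
\[
\|M-\Mh\|\le\tn{M-\Mh}\le\zeta.
\]
It can be implemented in an expected $O\big((|\Omega|+nr)\,r^{1-\delta}\,T\log n\big)$ operations.
\end{theorem}

Recall that $M$ is $\mu$-incoherent, for $\mu\ge1$, if $a_i=\mu r/n$ and $b_j=\mu r/d$ are valid bounds. Without noise, $\Delta$ need not be supplied.

\begin{corollary}\label{cor:main}
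Let $\alpha,\delta,r$ be as above, $Z=0$ and $2^{-n}\le\epsilon\le1/2$. In each of the following settings one can find $\Mh$ of rank at most $r$ with $\|M-\Mh\|\le\epsilon\|M\|$, with probability $1-O(n^{-9})$.
\begin{enumerate}
\item $M$ is $\mu$-incoherent and sampling is uniform. The expected number of samples is $O(\mu nr\log^2n\log(n/\epsilon))$ and the expected time is $\tO(\mu nr^{2-\delta})$.
\item $M$ is arbitrary of rank at most $r$, and $\hat q_{ij}$ is proportional to $\|U^i\|^2+\|V^j\|^2+2/n$, truncated at $1$. The expected number of samples is $O(nr\log^2n\log(n/\epsilon))$ and the expected time is $\tO(nr^{2-\delta})$.
\end{enumerate}
\end{corollary}

\subsection{Computation complexity:}\label{sec:cost}

Splitting takes $O(T|\Omega|)$ operations. Each round then performs three kinds of work.

First, it evaluates the factored matrix $\Mh^{(t)}$ on $\Omega_t\subseteq\Omega$, and it multiplies $S$ or $S^T$ by $O(\log n)$ matrices with at most $r$ columns. Done directly, each of these costs $|\Omega_t|r$. We use Theorem~\ref{thm:entries} instead, with $\eta=\alpha/2$. Since $d^{\eta}\le\sqrt r$ and $r\le d$, each then costs
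\[
O\big(nr^{3/2}+|\Omega|(r^{1-\delta_0}+r^{1/2})\big).
\]

Second, it forms $O(\log n)$ dense products in which one dimension is at most $n$ and the other two are at most $r$. Strassen's algorithm \cite{Str} on $r\times r$ blocks does each in $O(nr^{1.81})$ operations.

Third, it diagonalizes two symmetric matrices of size at most $r$. The Gram matrix of $(WW^T)^kWG$ yields $Q$. If $L=Q^TW$ and $LL^T=O\,\mathrm{diag}(s_l^2)\,O^T$ with $s_l\ge0$, then $\St(QL)=QO\Theta O^TL$, where $\Theta$ is diagonal with entry $1-\tau/s_l$ when $s_l>\tau$ and $0$ otherwise. The two eigendecompositions cost $O(r^3)$, and $r^3\le r^2d^{1-\alpha}\le nr^{2-\alpha}$.

Together these give the time bound of Theorem~\ref{thm:main} with $\delta=\min\{\delta_0,\alpha,0.19\}$.

\subsection{Proof Overview:}\label{sec:overview}

We show that each round halves the bound on $\tn{M-\Mh^{(t)}}$. Write $W=M+N$. A bound on $\|N\|$ controls the spectral error of the next iterate. The next batch, however, is only accurate if that error is also spread over rows, columns and entries. For this we track powers of $N$. Let
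\[
\cN=\begin{pmatrix}0&N\\N^T&0\end{pmatrix},\qquad
\cO=\begin{pmatrix}U&0\\0&V\end{pmatrix},\qquad
(c_1,\dots,c_{n+d})=(a_1,\dots,a_n,b_1,\dots,b_d).
\]

\begin{lemma}[Sampling]\label{lem:sampling}
Let $\Mh$ be fixed with $\tn{M-\Mh}\le12\tau$, and let $\tn{Z}\le\tau/16$. Let $\Omega'$ contain each $(i,j)$ independently with probability $p_{ij}\ge\min\{1,C(a_i+b_j)\log^2n\}$. Put $N=\Mh+R_{\Omega'}(M+Z-\Mh)-M$. With probability at least $1-n^{-11}$,
\begin{equation}\label{eq:powers}
\|N\|\le\tau/8\qquad\text{and}\qquad\|e_i^T\cN^k\cO\|\le\sqrt{c_i}\,(\tau/4)^k\quad\text{for all $i$ and all $k\ge0$.}
\end{equation}
\end{lemma}

\begin{lemma}[Thresholding]\label{lem:threshold}
If $N$ satisfies \eqref{eq:powers}, then $\tn{\St(M+N)-M}\le5\tau$.
\end{lemma}

Singular values of $M$ below the threshold may be lost in a round, but they contribute only $O(\tau)$ to the error. This is why no condition number appears. It remains to account for the approximate subspace $Q$.

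\begin{lemma}[Subspace iteration]\label{lem:subspace}
If $\sigma_{r+1}(W)\le\tau/2$, then with probability at least $1-n^{-11}$ the matrix $Q$ in Algorithm~\ref{alg:main} satisfies $\|\St(QQ^TW)-\St(W)\|\le\tau/n$.
\end{lemma}

The three lemmas take the error from $12\tau$ to $6\tau$. They are proved in Appendix~\ref{app:completion}, together with Theorem~\ref{thm:main} and Corollary~\ref{cor:main}.

\subsection{Relative-error Approximation of a Matrix Product}\label{sec:product}

We now turn to the product problem of \cite{BJS}. The matrix $AB$ may be dense even when both factors are sparse, so we only apply it to blocks of vectors.

\begin{theorem}\label{thm:product}
For every $\alpha\in(0,1)$ there is $\delta>0$ such that the following holds. Let $A\in\R^{n_1\times d}$ and $B\in\R^{d\times n_2}$ have $m$ nonzeros in total, let $n=\max\{n_1,n_2,d\}$, let $n^{\alpha}\le r\le\min\{n_1,n_2\}$, and let $\epsilon\in(0,1)$. In an expected
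\[
\tO\Big(\frac{m\,r^{1-\delta}}{\sqrt\epsilon}+\frac{nr^2}{\epsilon}+\frac{r^3}{\epsilon^{3/2}}\Big)
\]
operations one can compute a factored matrix $P$ of rank at most $r$ such that, with probability at least $0.99$,
\[
\|AB-P\|_F\le(1+\epsilon)\|AB-(AB)_r\|_F\quad\text{and}\quad\|AB-P\|\le(1+\epsilon)\|AB-(AB)_r\|.
\]
\end{theorem}

Take $B=A^T$ and constant $\epsilon$. The running time is polynomially below $\nnz(A)r$ whenever $\nnz(A)$ exceeds $nr$ by a polynomial factor. This is consistent with the reduction of \cite{MW}, because Theorem~\ref{thm:entries} also speeds up the multiplication problem from which they reduce.

\section{Evaluating Sampled Entries of a Factored Matrix}\label{sec:entries}

\begin{theorem}\label{thm:entries}
For every $\eta\in(0,1)$ there is $\delta_0>0$ such that the following holds for all $n\ge d$, $X\in\R^{n\times r}$ and $Y\in\R^{d\times r}$.
\begin{enumerate}
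\item After preprocessing in an expected $O(nd^{\eta}r)$ operations, any entry of $XY^T$ can be computed exactly in $O(rd^{-\delta_0}+d^{\eta})$ operations.
\item If $S\in\R^{n\times d}$ has $m$ nonzeros, then $SY$ and $S^TX$ can be computed exactly in an expected $O\big(nd^{\eta}r+m(rd^{-\delta_0}+d^{\eta})\big)$ operations.
\end{enumerate}
Randomness is used only to find a combinatorial object that depends on $d$ and $\eta$ alone.
\end{theorem}

We describe the construction here and give the proofs in Appendix~\ref{app:entries}. Fix the constants
\[
w=4+\lceil11/\eta\rceil,\qquad q=(12w^3)^w,\qquad g=q/w,\qquad\gamma=q^{-5}.
\]
For a large integer $s$, let $H=\Z_q^s$ and $\beta=|H|=q^s$. We identify $\Z_q$ with $\{0,\dots,q-1\}$. Let $\chi(t)=\omega^t$, where $\omega\in\C$ is a primitive $q$-th root of unity. Every function $x:H\to\C$ has a unique expansion $x(h)=\sum_{f\in H}\hat x(f)\chi(\ip fh)$. The \emph{frequencies} of $x$ are those $f$ with $\hat x(f)\ne0$.

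\medskip
{\em Labels:} Write each $f\in H$ as $f=wu+v$ over the integers, with $u\in\{0,\dots,g-1\}^s$ and $v\in\{0,\dots,w-1\}^s$. Let $\bar m=q^{-1}\sum_{t=0}^{q-1}t^2$. Call $f$ \emph{good} if
\begin{enumerate}
\item[(i)] $\big|\,\|f\|^2-s\bar m\,\big|\le s/2$, and
\item[(ii)] permuting the coordinates of $u$ produces at least $(g/2)^s$ different vectors.
\end{enumerate}
Let $\cG$ be the set of good vectors and $\cB=H\setminus\cG$. A \emph{label} is a tuple $\pi=(\pi_1,\dots,\pi_w)$ of $s\times s$ permutation matrices. With it we associate two $ws\times s$ matrices and a map $\phi_\pi$:
\[
A_\pi=\begin{pmatrix}\pi_1\\\pi_2\\\vdots\\\pi_w\end{pmatrix},\qquad
B_\pi=\begin{pmatrix}\pi_1\\0\\\vdots\\0\end{pmatrix},\qquad
\phi_\pi(f)=A_\pi u+B_\pi v.
\]
Then $A_\pi^T\phi_\pi(f)=wu+v=f$. If $\phi_\pi(f)$ is read with a different label, the $w$ copies of $u$ are added in mismatched orders. The sum is then typically too short to be good.

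\begin{lemma}[Separation]\label{lem:labels}
For all sufficiently large $s$ we have $|\cB|\le\beta^{1-\gamma}$, and there is a set $\Pi$ of $\beta^{w-4}$ labels such that
\[
A_\pi^T\phi_\lambda(f)\in\cB\qquad\text{for all distinct }\pi,\lambda\in\Pi\text{ and all }f\in\cG.
\]
Such a set can be found in expected time $O(\beta^{2w})$.
\end{lemma}

{\em Encoding:} Let $K=H^2$ and $\cU=H^w\times H^2\times H^2\times K$, so that $|\cU|=\beta^{w+6}$. We write a point of $\cU$ as $(z,\theta,\theta',h)$ with $h=(h_1,h_2)$. An array $x:\Pi\times K\to\C$ holds one message $x(\lambda,\cdot)$ for each label. Let $\hat x(\lambda,f,h_2)$ be its Fourier coefficients in $h_1$. For a second array $y$, let $\hat y(\lambda,h_1,f)$ be its Fourier coefficients in $h_2$. Define functions on $\cU$ by
\begin{align*}
(E_1x)(z,\theta,\theta',h)&=\sum_{\lambda\in\Pi}\sum_{f\in\cG}\hat x(\lambda,f,h_2)\,\chi\big(\ip{\phi_\lambda(f)}{z}-\ip{(u,v)}{\theta}\big),\\
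(E_2y)(z,\theta,\theta',h)&=\sum_{\lambda\in\Pi}\sum_{f\in\cG}\hat y(\lambda,h_1,f)\,\chi\big(\ip{\phi_\lambda(f)}{z}-\ip{(u,v)}{\theta'}\big),
\end{align*}
where $f=wu+v$ as above. For $\pi,\rho\in\Pi$, define $\Gamma_{\pi\rho}:K\to\cU$ by $\Gamma_{\pi\rho}(h)=(z,\theta,\theta',h)$, where, modulo $q$,
\begin{equation}\label{eq:gamma}
z=A_\pi h_1+A_\rho h_2,\qquad
\theta=(A_\pi^TA_\rho h_2,\ B_\pi^TA_\rho h_2),\qquad
\theta'=(A_\rho^TA_\pi h_1,\ B_\rho^TA_\pi h_1).
\end{equation}
The coordinate $h_1$ selects message $\pi$ of $x$, and $h_2$ selects message $\rho$ of $y$. Each selection disturbs the other by a phase, which $\theta$ and $\theta'$ remove.

\begin{lemma}[Alignment]\label{lem:align}
For all arrays $x,y$ and all $\pi,\rho\in\Pi$:
\begin{enumerate}
\item for each fixed $h_2$, all frequencies of $h_1\mapsto x(\pi,h)-(E_1x)(\Gamma_{\pi\rho}(h))$ lie in $\cB$;
\item for each fixed $h_1$, all frequencies of $h_2\mapsto y(\rho,h)-(E_2y)(\Gamma_{\pi\rho}(h))$ lie in $\cB$.
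\end{enumerate}
\end{lemma}

{\em Evaluation:} Both messages are read at the same points of $\cU$. Their inner product is therefore a sum of values of the single function $E_1x\cdot E_2y$, plus corrections that involve only the frequencies in $\cB$. Storing those Fourier coefficients for every pair of rows would take quadratic space. So we write each row index as a string of $w$ labels and encode one position of the string at a time. A correction table then depends on the other row through only one label.

\appendix

\section{Concentration Inequalities and Other Tools}\label{app:tools}

\begin{lemma}[Matrix Bernstein inequality \cite{Tro}]\label{lem:bernstein}
Let $X_1,\dots,X_p$ be independent mean-zero $d_1\times d_2$ random matrices with $\|X_l\|\le L$. Suppose that $\|\sum_l\E X_lX_l^T\|$ and $\|\sum_l\E X_l^TX_l\|$ are at most $\sigma^2$. Then for all $t>0$,
\[
\Pr\Big[\Big\|\sum_lX_l\Big\|\ge t\Big]\le(d_1+d_2)\exp\Big(\frac{-t^2/2}{\sigma^2+Lt/3}\Big).
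\]
\end{lemma}

\begin{lemma}[Soft thresholding \cite{CCS}]\label{lem:prox}
$\St(W)$ is the unique minimizer of $X\mapsto\frac12\|X-W\|_F^2+\tau\|X\|_*$.
\end{lemma}

\begin{lemma}[Inverse of a Gaussian matrix \cite{SST}]\label{lem:gauss}
A standard Gaussian $r\times r$ matrix $G$ satisfies $\Pr[\|G^{-1}\|\ge t]\le2.35\sqrt r/t$ for all $t>0$.
\end{lemma}

\begin{lemma}[Block Krylov iteration \cite{MM}]\label{lem:krylov}
Let $F$ have at most $n$ rows and columns. There is an algorithm that returns a matrix $Q$ with $r$ orthonormal columns such that, with probability at least $0.99$, $F-QQ^TF$ has norm at most $1+\epsilon$ times that of $F-F_r$, in both the Frobenius and the spectral norm. It multiplies $F$ or $F^T$ by $O(\log n/\sqrt\epsilon)$ matrices with $r$ columns, and uses $\tO(nr^2/\epsilon+r^3/\epsilon^{3/2})$ further operations.
\end{lemma}

\section{Proofs of section~\ref{sec:completion}}\label{app:completion}

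\subsection{Sampling}

\begin{proof}[Proof of Lemma~\ref{lem:sampling}]
Put $\nu=\tau/8$, $\Lambda=C\log^2n$ and $E=M+Z-\Mh$, so that $\tn{E}\le13\tau$ and $\tn{Z}\le\nu/2$. We have $N=Z+\xi$, where $\xi=R_{\Omega'}(E)-E$ has independent mean-zero entries. An entry with $p_{ij}=1$ vanishes. Hence in all cases
\begin{equation}\label{eq:xi}
|\xi_{ij}|\le\frac{13\tau\sqrt{a_ib_j}}{\Lambda(a_i+b_j)},\qquad
\E\,\xi_{ij}^2\le\frac{E_{ij}^2}{\Lambda(a_i+b_j)}.
\end{equation}

{\it The spectral norm.} Each summand $\xi_{ij}e_ie_j^T$ has norm at most $13\tau/\Lambda$. The variances in row $i$ sum to at most $\|E^i\|^2/(\Lambda a_i)\le169\tau^2/\Lambda$, and the same bound holds for columns. By Lemma~\ref{lem:bernstein}, $\|\xi\|\le\nu/2$, and so $\|N\|\le\nu$, except with probability $2ne^{-c'\Lambda}$. Here $c'>0$ is an absolute constant independent of $C$.

{\it One row against a fixed matrix.} For $X$ with $n+d$ rows and at most $2r$ columns, let
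\[
\|X\|_c=\max\Big\{\|X\|,\ \max_j\|X^j\|/\sqrt{c_j}\Big\}.
\]
We claim that for fixed $X$, a fixed index $i$ and a fixed set $J$,
\begin{equation}\label{eq:row}
\Big\|\sum_{j\in J}\cN_{ij}X^j\Big\|\le\nu\sqrt{c_i}\,\|X\|_c
\end{equation}
except with probability $3ne^{-c'\Lambda}$. Scale so that $\|X\|_c=1$, and take $i\le n$; the case $i>n$ is the same with rows and columns exchanged. The contribution of $Z$ is at most $\|Z^i\|\|X\|\le\nu\sqrt{a_i}/2$. The random summands are $\xi_{ij}X^{n+j}$, with $\|X^{n+j}\|\le\sqrt{b_j}$. By \eqref{eq:xi}, each has norm at most $13\tau\sqrt{a_i}/\Lambda$, and their second moments sum to at most $\|E^i\|^2/\Lambda\le169\tau^2a_i/\Lambda$. Lemma~\ref{lem:bernstein} with $t=\nu\sqrt{a_i}/2$ proves the claim.

{\it Powers.} Let $k_0=\lceil\log_2n\rceil$. For a set $I$ of indices, let $\cN_I$ be $\cN$ with the rows and columns in $I$ set to zero, and write $I+i$ for $I\cup\{i\}$. Row $i$ of $\cN_I$ is independent of $\cN_{I+i}$. Conditioning on the latter and applying \eqref{eq:row} gives
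\begin{equation}\label{eq:loo}
\|e_i^T\cN_I\cN_{I+i}^k\cO\|\le\nu\sqrt{c_i}\,\|\cN_{I+i}^k\cO\|_c
\end{equation}
with the same failure probability. There are $e^{O(\log^2n)}$ triples $(I,i,k)$ with $|I|<k_0$, $i\notin I$ and $k<k_0$. For large $C$, all of these inequalities and the bound $\|N\|\le\nu$ hold together with probability at least $1-n^{-11}$. Assume that they do. Then $\|\cN_I\|\le\nu$ for every $I$.

We prove by induction on $k$ that $\|\cN_I^k\cO\|_c\le(2\nu)^k$ whenever $|I|+k\le k_0$. For $k=0$ this follows from the definition of the weights. Let $k\ge1$. The spectral norm is at most $\nu^k$, and the rows in $I$ vanish. For $i\notin I$, expand the power as a sum over walks starting at $i$, and group the walks by the time $l$ of their last visit to $i$. Since $\cN$ has zero diagonal,
\[
e_i^T\cN_I^k=(\cN_I^k)_{ii}\,e_i^T+\sum_{l=0}^{k-1}(\cN_I^l)_{ii}\;e_i^T\cN_I\cN_{I+i}^{k-1-l}.
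\]
By \eqref{eq:loo} and the induction hypothesis,
\[
\|e_i^T\cN_I^k\cO\|\le\sqrt{c_i}\Big(\nu^k+\sum_{l=0}^{k-1}\nu^{l+1}(2\nu)^{k-1-l}\Big)=\sqrt{c_i}\,(2\nu)^k.
\]
Taking $I=\emptyset$ proves \eqref{eq:powers} for $k\le k_0$. For $k>k_0$ we have $\|e_i^T\cN^k\cO\|\le\nu^k\le(2\nu)^k/n\le\sqrt{c_i}\,(2\nu)^k$.
\end{proof}

\subsection{Thresholding analysis}

\begin{proof}[Proof of Lemma~\ref{lem:threshold}]
Let $W=M+N$, and let $\widehat U\widehat\Sigma\widehat V^T$ be the part of its SVD with singular values above $\tau$. If this part is empty, all products below that involve it are zero. Let $\mathcal M$ be formed from $M$ as $\cN$ is from $N$, and let $\widehat\cO=\binom{\widehat U}{\widehat V}$. Then $\|\widehat\cO\|\le\sqrt2$ and
\[
\widehat\cO=\mathcal M\widehat\cO\widehat\Sigma^{-1}+\cN\widehat\cO\widehat\Sigma^{-1}.
\]
The first term on the right has the form $\cO J$, and the same equation shows $\|J\|\le\sqrt2\,(1+1/8)\le2$. Iterating gives the convergent series $\widehat\cO=\sum_{k\ge0}\cN^k\cO J\widehat\Sigma^{-k}$. By \eqref{eq:powers},
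\begin{equation}\label{eq:NO}
\|e_i^T\cN\widehat\cO\|\le\sum_{k\ge0}2\sqrt{c_i}\,(\tau/4)^{k+1}\tau^{-k}=\tfrac23\tau\sqrt{c_i}.
\end{equation}
The two blocks of $\cN\widehat\cO$ are $N\widehat V$ and $N^T\widehat U$.

Let $P=UU^T$ and $P'=VV^T$, so that $\|e_i^TP\|\le\sqrt{a_i}$ and $\|P'e_j\|\le\sqrt{b_j}$. Define
\[
F=(I-P)\widehat U\widehat\Sigma=(I-P)N\widehat V,\qquad
F'=(I-P')\widehat V\widehat\Sigma=(I-P')N^T\widehat U.
\]
By \eqref{eq:NO}, row $i$ of $F$ has norm at most $(\frac23+\frac18)\tau\sqrt{a_i}\le\tau\sqrt{a_i}$. In the same way, row $j$ of $F'$ has norm at most $\tau\sqrt{b_j}$.

Now let $D=\St(W)-M$. Then $\|D\|\le\tau+\|N\|\le2\tau$. With $\Theta=I-\tau\widehat\Sigma^{-1}$ we have $\|\Theta\|\le1$ and $\St(W)=\widehat U\widehat\Sigma\Theta\widehat V^T$. Therefore
\[
(I-P)D=F\Theta\widehat V^T,\qquad D(I-P')=\widehat U\Theta F'^T,\qquad(I-P)D(I-P')=F\Theta\widehat\Sigma^{-1}F'^T.
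\]
Writing $D=PD+(I-P)D$ gives $\|D^i\|\le3\tau\sqrt{a_i}$, and symmetrically $\|D_j\|\le3\tau\sqrt{b_j}$. Finally, write
\[
D=PDP'+(I-P)DP'+PD(I-P')+(I-P)D(I-P').
\]
The $(i,j)$ entry of the first term is at most $2\tau\sqrt{a_ib_j}$ in absolute value, and that of each other term is at most $\tau\sqrt{a_ib_j}$. Hence $\tn{D}\le5\tau$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:subspace}]
Split the SVD as $W=U_1\Sigma_1V_1^T+U_2\Sigma_2V_2^T$, where the first part has the top $r$ singular values $\sigma_l$, with left singular vectors $u_l$. The matrices $G_1=V_1^TG$ and $G_2=V_2^TG$ are standard Gaussian. By Lemma~\ref{lem:gauss} and Markov's inequality for $\|G_2\|_F^2$, we have $\|G_2G_1^{-1}\|\le n^{25}$ with probability at least $1-n^{-11}$. The range of $Q$ contains the columns of
\[
(WW^T)^kWGG_1^{-1}=U_1\Sigma_1^{2k+1}+U_2\Sigma_2^{2k+1}G_2G_1^{-1}.
\]
Every $l$ with $\sigma_l>\tau$ has $l\le r$, and for such $l$ we get
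\[
\sigma_l\|(I-QQ^T)u_l\|\le\sigma_l^{-2k}(\tau/2)^{2k+1}n^{25}\le\tau4^{-k}n^{25}.
\]
Let $X=\St(W)$ and $D=(I-QQ^T)X$. Summing over $l$ gives $\|D\|_*\le\tau/(3n^2)$ for large $C$.

Let $\Psi$ be the objective in Lemma~\ref{lem:prox}, and let $X'=\St(QQ^TW)$. On matrices whose columns lie in the range of $Q$, replacing $W$ by $QQ^TW$ changes $\Psi$ by a constant. So $X'$, which is such a matrix, minimizes $\Psi$ among them. In particular $\Psi(X')\le\Psi(QQ^TX)$. We now use the strong convexity of $\Psi$, the bound $\|QQ^TX\|_*\le\|X\|_*$, and $\|W-X\|\le\tau$:
\[
\tfrac12\|X'-X\|_F^2\le\Psi(QQ^TX)-\Psi(X)\le\ip{W-X}{D}+\tfrac12\|D\|_F^2\le\tau\|D\|_*+\tfrac12\|D\|_*^2\le\frac{\tau^2}{2n^2}.\qedhere
\]
\end{proof}

\subsection{Proofs of the theorems}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We show that $\tn{M-\Mh^{(t)}}\le2^{-t}\Delta$ for $0\le t\le T$. For $t=0$ this holds because $\tn{M}=\|M\|\le\Delta$. Suppose it holds for some $t<T$, and let $\tau=2^{-t}\Delta/12$. By the choice of $T$ we have $2^{-t}\Delta>\zeta$, so $\tn{Z}\le12\tau/200\le\tau/16$.

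The batch $\Omega_t$ is independent of $\Mh^{(t)}$, and by \eqref{eq:prob} its probabilities meet the requirement of Lemma~\ref{lem:sampling}. So, except with probability $n^{-11}$, the matrix $N=W-M$ satisfies \eqref{eq:powers}. In that case $\sigma_{r+1}(W)\le\|N\|\le\tau/8$. Lemmas~\ref{lem:threshold} and~\ref{lem:subspace} then give, except with a further probability $n^{-11}$,
\[
\tn{M-\Mh^{(t+1)}}\le\tn{M-\St(W)}+n\|\St(W)-\St(QQ^TW)\|\le6\tau=2^{-t-1}\Delta.
\]
A union bound over the rounds and $2^{-T}\Delta\le\zeta$ prove the error bound. Each iterate has rank at most $r$ by construction. The running time was bounded in Section~\ref{sec:cost}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
In the first setting take $a_i=\mu r/n$ and $b_j=\mu r/d$, so that $\sum_{ij}(a_i+b_j)\le2\mu nr$. In the second take $a_i=\|U^i\|^2+1/n$ and $b_j=\|V^j\|^2+1/n$, so that $\sum_{ij}(a_i+b_j)\le4nr$. Let $T=\lceil\log_2(3\sqrt n/\epsilon)\rceil=O(n)$ and
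\[
\hat q_{ij}=\min\{1,\ C(T+1)(a_i+b_j)\log^2n\},
\]
and split the sample into $T+1$ batches. Use the extra batch $\Omega'$ to set $\Delta=2\|R_{\Omega'}(M)\|_F$, and return zero if $\Delta=0$. For $M\ne0$, Lemma~\ref{lem:sampling} with $\Mh=0$ and $\tau=\|M\|/12$ gives $\|R_{\Omega'}(M)-M\|\le\|M\|/2$ with probability at least $1-n^{-11}$. Then $\|M\|\le\Delta\le3\sqrt n\,\|M\|$. Run the $T$ rounds on the other batches and apply the proof of Theorem~\ref{thm:main} with $\zeta=\epsilon\Delta/(3\sqrt n)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:product}]
Pad $A$ and $B$ with zeros to size $n\times n$, and apply part 2 of Theorem~\ref{thm:entries} with $\eta=\alpha/2$. Since $n^{\eta}\le\sqrt r$ and $r\le n$, multiplying $A$, $B$ or a transpose by $r$ columns costs $O(nr^{3/2}+mr^{1-\delta})$, with $\delta=\min\{\delta_0,1/2\}$. Apply Lemma~\ref{lem:krylov} to $F=AB$, multiplying by one factor at a time. Return $P=Q\,(B^TA^TQ)^T$, which takes two more such multiplications.
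\end{proof}

\section{Proofs of section~\ref{sec:entries}}\label{app:entries}

\subsection{Labels and alignment}

\begin{proof}[Proof of Lemma~\ref{lem:labels}]
Let $f$ be uniform in $H$. By Hoeffding's inequality, condition (i) fails with probability at most $2e^{-s/(2q^4)}$. The vector $u$ is uniform among $g^s$ vectors, which fall into at most $(s+1)^g$ orbits under permutation of coordinates. So condition (ii) fails with probability at most $(s+1)^g2^{-s}$. Since $\gamma\ln q<1/(2q^4)$, the sum of these probabilities is at most $\beta^{-\gamma}$ for large $s$.

Now fix $f=wu+v\in\cG$. Let one of the labels $\pi,\lambda$ be fixed and the other uniformly random. The permutations $\psi_k=\pi_k^T\lambda_k$ are then independent and uniform. We have
\[
y:=A_\pi^T\phi_\lambda(f)=y_1+\dots+y_w,\qquad y_1=\psi_1(u+v),\qquad y_k=\psi_ku\quad(k\ge2).
\]
The entries of $y$ lie between $0$ and $w(g-1)+w-1=q-1$, so no reduction modulo $q$ occurs. Consider the identity
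\[
\sum_{k<l}\|y_k-y_l\|^2=w\sum_k\|y_k\|^2-\|y\|^2.
\]
The first term on the right does not depend on the permutations. When all of them are the identity, $y=f$ and the left side is $(w-1)\|v\|^2$. If $y$ is good, condition (i) for $f$ and $y$ therefore gives
\[
\sum_{k<l}\|y_k-y_l\|^2=(w-1)\|v\|^2+\|f\|^2-\|y\|^2\le(w-1)^3s+s\le w^4s.
\]
By Cauchy--Schwarz, $\|y_k-y_1\|_1\le w^2s$ for every $k\ge2$. The number of vectors in $\Z^s$ with $\ell_1$ norm at most $w^2s$ is at most
\[
2^s\binom{(w^2+1)s}{s}\le\big(2e(w^2+1)\big)^s\le(6w^2)^s.
\]
Given $y_1$, the vectors $y_2,\dots,y_w$ are independent, and by (ii) each is uniform on a set of size at least $(g/2)^s$. Hence
\[
\Pr[y\in\cG]\le\Big(\frac{12w^2}{g}\Big)^{(w-1)s}=\Big(\frac{12w^3}{q}\Big)^{(w-1)s}\le\beta^{-(w-2)},
\]
where the last step uses $(12w^3)^{w-1}\le q$.

Say that two labels conflict if, in one of the two orders, some $f\in\cG$ gives a good $y$. In particular, a label conflicts with itself. A random label conflicts with a fixed one with probability at most $2\beta^{-(w-3)}$. Build $\Pi$ by drawing random labels and keeping those that conflict with none kept so far. Until $\beta^{w-4}$ labels have been kept, each draw is rejected with probability at most $2/\beta\le1/2$. Testing a pair takes $O(s\beta)$ operations, so the expected total time is $O(s\beta^{2w-7})=O(\beta^{2w})$.
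\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:align}]
We prove the first statement; the second is symmetric. Fix $h_2$, which also fixes $\theta$ in \eqref{eq:gamma}. The function $E_1x$ does not depend on $\theta'$ or on the coordinate $h_1$ of its argument. So in $(E_1x)(\Gamma_{\pi\rho}(h))$ the variable $h_1$ enters only through $z$, and the term indexed by $(\lambda,f)$ equals
\[
\hat x(\lambda,f,h_2)\;\chi\big(\ip{\phi_\lambda(f)}{A_\rho h_2}-\ip{(u,v)}{\theta}\big)\;\chi\big(\ip{A_\pi^T\phi_\lambda(f)}{h_1}\big).
\]
For $\lambda\ne\pi$, its frequency $A_\pi^T\phi_\lambda(f)$ lies in $\cB$ by Lemma~\ref{lem:labels}. For $\lambda=\pi$ the frequency is $f$, and the middle factor is $1$, because
\[
\ip{\phi_\pi(f)}{A_\rho h_2}=\ip{u}{A_\pi^TA_\rho h_2}+\ip{v}{B_\pi^TA_\rho h_2}\equiv\ip{(u,v)}{\theta}\pmod q.
\]
The terms with $\lambda=\pi$ thus add up to the part of $x(\pi,h)$ with frequencies in $\cG$. Everything left in the difference has frequency in $\cB$.
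\end{proof}

\subsection{Evaluation}

\begin{proof}[Proof of Theorem~\ref{thm:entries}]
Split the rows of $X$ into $\lceil n/d\rceil$ groups of at most $d$ rows and treat each group separately. For part 1 it is then enough to consider $n=d$.

{\it Indices.} Take the least $s$ for which Lemma~\ref{lem:labels} applies and $D:=|\Pi|^w=\beta^{w(w-4)}\ge d$. Then $D=O(d)$. Let $r'=\lceil r/\beta^{2w}\rceil$. After padding with zeros, index the rows of $X$ and $Y$ by $\Pi^w$ and their columns by $K^w\times[r']$. Pairing the $t$-th label of the row with the $t$-th component of the column, we regard $X$ and $Y$ as arrays $X_0,Y_0$ on $(\Pi\times K)^w\times[r']$.

{\it Preprocessing.} We find $\Pi$ and tabulate the maps $\Gamma_{\pi\rho}$ and the matrices of $E_1$ and $E_2$. This takes $O(\beta^{2w+6})$ expected operations. We then compute the following.
\begin{enumerate}
\item[(a)] For $t=1,\dots,w$, the array $X_t$ obtained by applying $E_1$ to $X_{t-1}$ in its $t$-th argument, with all other arguments fixed, and the array $Y_t$ obtained in the same way from $E_2$ and $Y_{t-1}$. Both are defined on $\cU^t\times(\Pi\times K)^{w-t}\times[r']$.
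\item[(b)] The array $\Phi(p)=\sum_{e\in[r']}X_w(p,e)\,Y_w(p,e)$ for $p\in\cU^w$.
\item[(c)] For each $t$, each pair $\pi,\rho\in\Pi$, and each value of all arguments other than the $t$-th, four functions of $h\in K$. They are obtained by substituting into the $t$-th argument $(\pi,h)$ in $X_{t-1}$, $(\rho,h)$ in $Y_{t-1}$, and $\Gamma_{\pi\rho}(h)$ in $X_t$ and in $Y_t$. For each function we store its Fourier coefficients in $h_1$ and, separately, in $h_2$.
\end{enumerate}
Since $|\Pi\times K|=\beta^{w-2}\le|\cU|$, each array in (a) has at most $\beta^{w(w+6)}r'$ entries, and each entry is a sum of $\beta^{w-2}$ terms. Step (b) costs no more. Step (c) produces $O(|\Pi|^2|\cU|^{w-1}\beta^2r')$ numbers, each a sum of $\beta$ terms. The total is
\[
O(\beta^{w^2+7w}r')=O(D^{1+11/(w-4)}r')=O(d^{1+\eta}r).
\]

{\it The identity.} Let $i=(\pi^1,\dots,\pi^w)$ and $j=(\rho^1,\dots,\rho^w)$ be a query, and abbreviate $\Gamma^t=\Gamma_{\pi^t\rho^t}$. For $0\le t\le w$ define vectors indexed by $(h^1,\dots,h^w,e)\in K^w\times[r']$:
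\begin{align*}
x_t&=X_t\big(\Gamma^1(h^1),\dots,\Gamma^t(h^t),(\pi^{t+1},h^{t+1}),\dots,(\pi^w,h^w),e\big),\\
y_t&=Y_t\big(\Gamma^1(h^1),\dots,\Gamma^t(h^t),(\rho^{t+1},h^{t+1}),\dots,(\rho^w,h^w),e\big).
\end{align*}
Let $x\cdot y$ denote the sum of the products of corresponding entries, without conjugation. Then $(XY^T)_{ij}=x_0\cdot y_0$, and by telescoping,
\begin{equation}\label{eq:telescope}
(XY^T)_{ij}=x_w\cdot y_w+\sum_{t=1}^w\Big[(x_{t-1}-x_t)\cdot y_{t-1}+x_t\cdot(y_{t-1}-y_t)\Big].
\end{equation}

{\it The shared term.} The vectors $x_w$ and $y_w$ are read at the same points, so
\[
x_w\cdot y_w=\sum_{h^1,\dots,h^w\in K}\Phi\big(\Gamma^1(h^1),\dots,\Gamma^w(h^w)\big).
\]
This takes $O(\beta^{2w})$ operations, however large $r$ is.

{\it The corrections.} Fix $t$, and fix $e$ and all of the $2w$ coordinates in $H$ except $h^t_1$. Apply Lemma~\ref{lem:align} to the array on $\Pi\times K$ obtained from $X_{t-1}$ by fixing its other arguments at the resulting values. It shows that $x_{t-1}-x_t$, as a function of $h_1^t$, has all its frequencies in $\cB$. Taking Fourier coefficients in $h_1^t$,
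\[
\sum_{h_1^t\in H}(x_{t-1}-x_t)\,y_{t-1}=\beta\sum_{f\in\cB}\big(\hat x_{t-1}(f)-\hat x_t(f)\big)\,\hat y_{t-1}(-f).
\]
Every coefficient on the right was stored in (c) for the pair $(\pi^t,\rho^t)$. Its address is found in $O(w)=O(1)$ operations from the tables of the maps $\Gamma$. Summing over the fixed coordinates, we obtain $(x_{t-1}-x_t)\cdot y_{t-1}$ in
\[
O(|\cB|\,\beta^{2w-1}r')=O(r\beta^{-\gamma}+\beta^{2w})
\]
operations. The term $x_t\cdot(y_{t-1}-y_t)$ is computed in the same way, using $h_2^t$ and the second part of Lemma~\ref{lem:align}.

There are $2w$ corrections in \eqref{eq:telescope}. Since $\beta^{2w}=D^{2/(w-4)}=O(d^{\eta})$ and $\beta\ge d^{1/w^2}$, part 1 follows with $\delta_0=\gamma/w^2$.

{\it Products with a sparse matrix.} We use the transposition principle for linear circuits \cite{BCS}. Let $\Omega$ be the support of $S$, and fix $Y$. Consider the preprocessing followed by the $m$ queries in $\Omega$. Every operation on a value that depends on $X$ is an addition, a subtraction, or a multiplication by a number that does not depend on $X$. The sequence of operations does not depend on $X$ either. By computing the arrays that depend only on $Y$, we can therefore write down a linear circuit for the map $X\mapsto\big((XY^T)_{ij}\big)_{(i,j)\in\Omega}$. Its size, and the time to write it down, are $O(nd^{\eta}r+m(rd^{-\delta_0}+d^{\eta}))$.

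Each coefficient of the map is the sum, over paths from an input to an output, of the product of the scalars on the path. Reversing all edges and keeping their scalars thus gives a circuit of the same size for the transposed map. Since
\[
\sum_{(i,j)\in\Omega}S_{ij}(XY^T)_{ij}=\sum_{i,l}X_{il}(SY)_{il},
\]
the transposed map sends $S$ to $SY$. Fixing $X$ instead of $Y$ gives $S^TX$. Finally, each complex operation is a constant number of real operations. This proves part 2.
\end{proof}

\end{document}
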